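\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\ssec}{\subsection}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\ad}{\on{ad}}
\newcommand{\hgt}{\on{ht}}
\newcommand{\vol}{\on{vol}}
\newcommand{\Av}{\operatorname*{Av}}
\newcommand{\Ade}{{\mathbb A}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\gf}{{\mathfrak g}}
\newcommand{\hf}{{\mathfrak h}}
\newcommand{\cf}{{\mathfrak c}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Oc}{{\mathcal O}}
\newcommand{\tX}{{\widetilde X}}
\newcommand{\kb}{{\overline k}}

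\title{Mixing of torus packets in higher rank over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The mixing conjecture of Michel and Venkatesh predicts that a random CM point and its translate by an ideal class become independent when the class contains no ideal of small norm. We prove the corresponding statement for every split simply connected simple group $G$ over a function field with large constant field. It holds for any number of simultaneous translates, with a power saving and with no splitting condition. As in the original conjecture, the discriminants are fundamental.

A packet lies in a fiber of the Hitchin map, and this fiber is a torsor over a Prym variety. Its translates map it to a power of $\Bun_G$. The geometric core of the paper is that this map is smooth outside a set of large codimension, unless two of the translates differ by a short Hecke modification. The top cohomology of the relevant varieties is therefore lisse as the cameral cover and the translates vary. An estimate on average then implies an estimate for each packet and each choice of translates.

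We define the objects in \ref{0.1} and describe the result in \ref{0.2}. Examples, earlier work and conventions follow in \ref{0.3}--\ref{0.5}.

\ssec{Packets and their translates}\label{0.1}
Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $k={\mathbb F}_q$, with function field $K$ and adeles $\Ade$. Give $\Omega=G(K)\backslash G(\Ade)$ its invariant probability measure. For an effective divisor $S$, let $U_S\subset\prod_vG(\Oc_v)$ be the principal congruence subgroup. A function on $\Omega$ has \emph{level} $S$ if it is $U_S$-invariant.

An element $\xi\in G(\Ade)$ defines a generically trivialized $G$-bundle $E$. Let $L$ be a line bundle of even degree $n>2g$, and let $\phi\in H^0(X,\ad E\otimes L)$ be a section whose discriminant has only simple zeros. Its generic centralizer is an anisotropic maximal torus $T\subset G_K$. Put $[T]=T(K)\backslash T(\Ade)$, with its Haar probability measure. We call $[T]\xi\subset\Omega$ a \emph{fundamental packet of degree $n$}.

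For $u\in G_{ad}(\Ade)$, let $|u|_v$ be the least $m\ge0$ such that $\on{Ad}(u_v)\gf(\Oc_v)\subset\varpi_v^{-m}\gf(\Oc_v)$. Put $|u|=\sum_v|u|_v\deg v$. The \emph{height} of $t\in T(\Ade)$ is
$$\hgt(t)=\min_{\tau\in T_{ad}(K)}|\xi^{-1}\tau^{-1}t\xi|.$$
It is symmetric and subadditive, and it does not change when $\xi$ moves in $T(\Ade)\xi$.

\ssec{The result}\label{0.2}
Let $t_1,\dots,t_e\in T(\Ade)$, and let $H$ be the minimum of $n$ and the heights $\hgt(t_it_j^{-1})$, $i\ne j$. Theorem \ref{main} states that, for functions $F_i$ of level $S$ bounded by $1$,
$$\Big|\int_{[T]}\prod_{i=1}^eF_i(zt_i\xi)\,dz-\prod_{i=1}^e\int_\Omega F_i\Big|\le q^{\,C(g+1+\deg S)-cH}.$$
We require $q\ge q_0$, and that the characteristic exceed twice the Coxeter number. The positive constants $c$, $C$, $q_0$ depend only on $G$ and $e$.

In particular, for fixed $X$ the joint packets equidistribute in $\Omega^e$, with no escape of mass, whenever $H\to\infty$.

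\ssec{Examples and limits}\label{0.3}
For $G=SL(2)$, the field $\phi$ defines a double cover of $X$. Then $\hgt(t)$ is the least degree of an effective divisor in the class of $t$, modulo divisors coming from $X$. Thus $q^{\hgt(t)}$ is the minimal norm that appears in the conjecture of Michel and Venkatesh.

For $G=SL(m)$, a packet consists of line bundles $N$ with fixed norm on a smooth, simply branched spectral curve $\pi:Y\to X$. The theorem says that the rank $m$ bundles $\pi_*(N\otimes N_i)$, where $N_i$ is the line bundle defined by $t_i$, are asymptotically independent.

A height condition is necessary. We will see in \ref{theta} that a translate of bounded height is given on the whole packet by a correspondence of bounded level. We do not treat small $q$, discriminants with multiple zeros, or number fields.

\ssec{Earlier work}\label{0.4}
The conjecture was stated in \cite{MV} as a refinement of Duke's theorem \cite{Du}. For forms of $PGL(2)$ over $\mathbb Q$, translates of small norm were treated by Ellenberg, Michel and Venkatesh \cite{EMV}. Conditional proofs were given by Khayutin \cite{Kh} and by Blomer, Brumley and Khayutin \cite{BBK}. A recent preprint of Kim \cite{Ki} gives an unconditional proof for CM points.

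Over ${\mathbb F}_q(t)$, the case of two translates for $PGL(2)$ is due to Shende and Tsimerman \cite{ST} and to Sawin \cite{Sa1}. In \cite{ST} the problem is presented as a case of the general equidistribution conjecture for adelic orbits, in which the torus has low rank in the ambient group. Our theorem is the case of a diagonal torus of rank $\on{rk}G$ in $G^e$.

In higher rank, the results that we know concern a single packet, for cubic fields \cite{ELMV} and for totally real fields of prime degree \cite{OAI}. We know of no earlier mixing theorem for arbitrary translates when $\on{rk}G>1$.

We borrow several ideas.
\begin{itemize}
\item The description of the regular centralizer by the cameral cover, and its simply transitive action on Higgs bundles, are due to Donagi and Gaitsgory \cite{DG}. We use Ng\^o's version in positive characteristic \cite{Ng}.
\item Controlling the top cohomology and bounding the rest is the plan of \cite{ST}. Vanishing cycles are used for a similar purpose in \cite{Sa2}.
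\item Averaging over a few torus translates is Venkatesh's method \cite{Ve}, and placing a short translate on a Hecke correspondence comes from \cite{EMV}.
\item Section \ref{sectrans} is an argument of Grauert--M\"ulich type; compare \cite{LRT}.
\item The separation of scales in \ref{end} is customary in multiple mixing; compare \cite{BEG}.
\end{itemize}

\ssec{Conventions}\label{0.5}
The group $G$ is split, simply connected and almost simple, of rank $r$. We write $Z$ for its center, $T_0$ for a split maximal torus, $W$ for the Weyl group and $\Phi$ for the roots. The Chevalley map is $\chi$, and its components have degrees $d_1,\dots,d_r$. We assume $\on{char}k>2\max d_i$. Then $\gf$ is simple, its Killing form is nondegenerate, and the roots have distinct nonzero differentials.

Let $\lambda$ be the coroot of the highest root; its $W$-orbit generates $X_*(T_0)$. Fix a sum $R$ of Weyl modules that embeds $G$ as a closed subvariety of $\End R$. For a $G$-bundle $E$, put $\mu(E)=\mu_{\max}(\ad E)$. We set
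$$b=g+1+\deg S.$$

The letters $c$, $C$ and the symbol $O(\cdot)$ refer to positive constants that depend only on $G$ and $e$ and may change from line to line. Let $k_j$ be the extension of $k$ of degree $j$, and $Q=q^j$. The symbol $\ll$ refers to $j\to\infty$, with a constant that may depend on all the data over $k$. Points of a groupoid are counted with weight $1/|\Aut|$, and $\Av$ denotes the average.

\part{Statements}

\section{Hitchin fibers}

\ssec{}
Let $\A\subset\bigoplus_iH^0(X,L^{d_i})$ be the open set where the discriminant has simple zeros. Let $\M\to\A$ be the stack of pairs $(E,\phi)$ with $\chi(\phi)\in\A$. For $a\in\A$, let $\tX_a\to X$ be the cameral cover. Let $J_a$ be the group scheme of $W$-equivariant maps $\tX_a\to T_0$, and $\Pc_a$ the Picard stack of $J_a$-torsors.

The next statement is taken from \cite{DG} and \cite[\S\S2.4, 4.3, 4.6, 4.7, 4.10, 4.11, 4.13, 6.1]{Ng}. It uses that $G$ is simply connected.

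\begin{prop}\label{abel}
The curve $\tX_a$ is smooth and geometrically connected. For $(E,\phi)\in\M_a$, the field $\phi$ is everywhere regular, and its centralizer is canonically $J_a$. The Lie algebra of the centralizer is a subbundle $\cf\subset\ad E$ isomorphic to $\bigoplus_iL^{1-d_i}$.

The stacks $\M$ and $\Pc$ are smooth and proper over $\A$, and $\M_a$ is a $\Pc_a$-torsor. Finally, $\Pc_a$ is a $Z$-gerbe over an abelian variety of dimension $d=\frac12|\Phi|n+r(g-1)$.
\end{prop}

The genus of $\tX_a$ is $O(n)$. There is a norm map from $T_0$-torsors on $\tX_a$ to $\Pc_a$, and its composition with pull-back is multiplication by $|W|$.

\ssec{Level structures}\label{level}
Let $\Bun_S$ be the stack of $G$-bundles trivialized over $S$. We have $\Bun_S(k)=\Omega/U_S$, and we write $m_S$ for the resulting probability measure.

Fix an everywhere regular element $\psi\in\gf\otimes H^0(S,L)$. Let $J_S$ be its centralizer in $G(\Oc_S)$, viewed as an algebraic group over $k$. Let $\A^S\subset\A$ be defined by $a|_S=\chi(\psi)$. Let $\M^S\to\A^S$ classify $(E,\phi)$ with a trivialization over $S$ in which $\phi|_S=\psi$. Then $\M^S_a$ is a $J_S$-torsor over $\M_a$. It is also a torsor under the stack $\Pc^S_a$ of $J_a$-torsors trivialized over $S$.

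Functions on $\Bun_S(k)$ are evaluated on $\M_a^S(k)$ by forgetting $\phi$. Characters of $\Pc^S_a(k)$ are evaluated on $\M^S_a(k)$ after choosing a base point.

Suppose that $v\notin S$ splits completely in $\tX_a$, and let $w$ be a point above it. Then $w$ identifies $J_a$ with $T_0$ over $\Oc_v$, and $\lambda(\varpi_v)$ defines an element $\lambda_w\in\Pc_a^S(k)$.

\ssec{Geometric heights}
Let $\sigma\in\Pc_a(\kb)$, let $p=(E,\phi)\in\M_a(\kb)$, and write $\sigma p=(E',\phi')$. Consider the rational isomorphisms of Lie algebra bundles $\ad E\dashrightarrow\ad E'$ over $\kb$ that carry $\phi$ to $\phi'$. Let $\hgt(\sigma)$ be the least degree of the polar divisor of such a map.

These maps are the rational sections of the $T_{ad}$-torsor induced by $\sigma$. All points of $\M_a(\kb)$ are isomorphic over every formal disc, so $\hgt(\sigma)$ does not depend on $p$.

For $\underline\sigma=(\sigma_1,\dots,\sigma_e)\in(\Pc^S_a)^e$, let $H(\underline\sigma)$ be the minimum of $n$ and the numbers $\hgt(\sigma_i\sigma_j^{-1})$, $i\ne j$. Define
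$$\pi_{\underline\sigma}:\M^S_a\to\Bun_S^e,\qquad p\mapsto(\sigma_1p,\dots,\sigma_ep).$$
This map is $J_S$-equivariant. Its non-smooth locus is therefore the preimage of a closed substack $B_{\underline\sigma}\subset\M_a$.

\section{The main theorems}

\ssec{}
The geometric result, proved in Section \ref{sectrans}, is the following.

\begin{thm}\label{trans}
Every component of $B_{\underline\sigma}$ has codimension at least $cH(\underline\sigma)-b$ in $\M_a$.
\end{thm}

In Section \ref{seccrude} we deduce an estimate that is useful when $H(\underline\sigma)$ is comparable to $n$, or when $q\to\infty$.

\begin{thm}\label{crude}
Let $a\in\A^S(k)$ with $\M^S_a(k)\neq\emptyset$. Let $\underline\sigma\in\Pc^S_a(k)^e$, and let $\eta$ be a character of $\Pc^S_a(k)$. For functions $F_i$ of level $S$ bounded by $1$,
$$\Big|\Av_{p\in\M_a^S(k)}\eta(p)\prod_iF_i(\sigma_ip)-\delta_{\eta,1}\prod_i\int F_i\Big|\le C^nq^{Cb-cH(\underline\sigma)}.$$
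\end{thm}

The factor $C^n$ is removed in Section \ref{secmain}.

\begin{thm}\label{main}
Given $G$ and $e\geq 1$, there are $c,C,q_0>0$ with the following property. Let $q\ge q_0$, let $[T]\xi$ be a fundamental packet of degree $n$, and let $t_1,\dots,t_e\in T(\Ade)$. Let $H$ be the minimum of $n$ and the heights $\hgt(t_it_j^{-1})$, $i\neq j$. Then for all functions $F_i$ of level $S$ bounded by $1$, the discrepancy
$$\Delta=\Big|\int_{[T]}\prod_iF_i(zt_i\xi)\,dz-\prod_i\int_\Omega F_i\Big|$$
satisfies $\Delta\le q^{Cb-cH}$.
\end{thm}

Both estimates are trivial unless $b$ is at most a small constant times the height parameter. We assume this in their proofs.

\part{Geometry of the forgetful map}

\section{Subbundles stable under the centralizer}

\ssec{}\label{elem}
In this part we work over $\kb$. We use three elementary facts about vector bundles on $X$.
\begin{itemize}
\item[(i)] $h^0(V)\le\on{rk}V\cdot\max(0,\mu_{\max}(V)+1)$.
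\item[(ii)] If $\mu_{\min}(V)\ge2g$, then $V$ is globally generated.
\item[(iii)] If $V(-D)$ is globally generated and $V\to V'$ is nonzero, then $H^0(V)\to H^0(V')$ has rank at least $\deg D+1-g$.
\end{itemize}
For (iii), take a section of $V(-D)$ with nonzero image and multiply it by $H^0(\Oc(D))$.

\begin{lem}\label{stable}
Let $(E,\phi)\in\M_a$, and let $\U\subset\ad E$ be a nonzero subbundle with $[\cf,\U]\subset\U$. If $\U$ is isotropic, its slope is negative. If $\U$ is orthogonal to $\cf$, its slope is at most $-n/2$.
\end{lem}

\begin{proof}
Over the function field of $\tX_a$, the space $\U$ is the sum of $\U\cap\cf$ and of the root spaces for a set $\Psi\subset\Phi$. Since $\tX_a$ is connected, $\Psi$ is $W$-stable, and so $\Psi=-\Psi$. If $\U$ is isotropic, then $\Psi$ is empty and $\U\subset\cf$. The first claim now follows from Proposition \ref{abel}.

If $\U\perp\cf$, then $\U$ is the sum of these root spaces. The Killing form on $\U$ has a nonzero discriminant $\delta\in H^0((\det\U)^{-2})$. The determinant of $\ad\phi$ on $\U$ divides the discriminant of $a$, so it has $|\Psi|n$ simple zeros. Its product with $\delta$ is the square of the Pfaffian of the form $\langle[\phi,x],y\rangle$. Hence $\delta$ vanishes at all these zeros, and $-2\deg\U\ge|\Psi|n$.
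\end{proof}

\begin{lem}\label{slope}
Let $Y\subset\M_a$ be closed and irreducible, of codimension $s$. At a general point of $Y$ we have $\mu(E)=O(s+g+1)$.
\end{lem}

\begin{proof}
Give $Y$ its reduced structure. Over a smooth dense open subset, the Harder--Narasimhan filtration of $V=\ad E$ exists in the family. Suppose $\mu(E)>0$. Since $\deg V=0$, the filtration has a step $V_1$ with $\mu_{\min}(V_1)>0$ and
$$\gamma:=\mu_{\min}(V_1)-\mu_{\max}(V/V_1)\ge\mu(E)/\dim G.$$
As $\Hom(V_1,V_1^*)=0$, the bundle $V_1$ is isotropic. By Lemma \ref{stable} it is not $\cf$-stable. So the map $\cf\to V_1^*\otimes V/V_1$ is nonzero.

The tangent space of $\M_a$ is $H^1(\cf)$, and $V_1$ deforms along $Y$. Hence $H^1(\cf)\to H^1(V_1^*\otimes V/V_1)$ has rank at most $s$. Its Serre dual is
$$H^0(V_1\otimes(V/V_1)^*\otimes\omega_X)\to H^0(\cf^*\otimes\omega_X).$$
Apply \ref{elem}(ii) to twists of $V_1$ and $(V/V_1)^*$, and then \ref{elem}(iii). The rank of this map is at least $\gamma-O(g+1)$.
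\end{proof}

\begin{lem}\label{heights}
Assume $g+1\le cn$. Let $t\in T(\Ade)$ define $\sigma\in\Pc_a(k)$. If $\hgt(\sigma)<n/8$, then $\hgt(\sigma)=\hgt(t)$.
\end{lem}

\begin{proof}
The number $\hgt(t)$ is the same minimum as $\hgt(\sigma)$, taken over maps defined over $k$. By Galois descent it suffices to show that there is at most one map with polar degree less than $n/8$. This may be checked at a general point of $\M_a$, where $\mu(E)<n/4$ by Lemma \ref{slope}.

Two such maps differ by an element $\tau$ of the generic adjoint torus, with polar divisor $D$ of degree less than $n/4$. The image of $\tau-1:\ad E(-D)\to\ad E$ is $\cf$-stable and orthogonal to $\cf$. If it is nonzero, its slope is at least $-\mu(E)-\deg D>-n/2$. This contradicts Lemma \ref{stable}.
\end{proof}

\section{Proof of Theorem \ref{trans}}\label{sectrans}

\ssec{Step 1: a gap in the slopes}
For $p\in\M_a$ write $\sigma_ip=(E_i,\phi_i)$ and $V=\bigoplus_i\ad E_i$. Equip $V$ with the sum of the Killing forms. Since the centralizers of the $\phi_i$ are canonically identified, $\cf$ embeds diagonally in $V$. The differential of $\pi_{\underline\sigma}$ is $H^1(\cf(-S))\to H^1(V(-S))$. By duality,
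$$p\in B_{\underline\sigma}\iff H^0(\cf^\perp\otimes\omega_X(S))\ne0.$$

Let $Y$ be a reduced component of $B_{\underline\sigma}$, of codimension $s$. We must show that $H(\underline\sigma)=O(s+b)$. At a general point of $Y$ we have $\mu_{\max}(\cf^\perp)\ge-2b$. We also have $\mu_{\max}(V)=O(s+b)$, by Lemma \ref{slope} applied to the translates $\sigma_iY$.

Let $M\ge2$ be a constant to be chosen. Among the numbers $t=M^j(s+b)$ with $1\le j\le e\dim G+1$, there is one for which $\cf^\perp$ has no Harder--Narasimhan slope in $[-Mt,-t)$. Let $\U\ne0$ be the part of $\cf^\perp$ with slopes $\ge-t$, and put $\hf=\U^\perp$. Then
$$\cf\subset\hf\subsetneq V,\qquad\mu_{\min}(\hf/\cf)>Mt.$$
Shrink $Y$ so that it is smooth and $\U$ is a subbundle in the family. The constants in $O(t)$ below do not depend on $M$.

\ssec{Step 2: differentiation}
We claim that
\begin{equation}\label{brackets}
[\hf,\cf]\subset\hf,\qquad[\hf,[\hf,\cf]]\subset\hf.
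\end{equation}

Fix $p\in Y$. A section $y=(y_i)\in H^0(\hf/\cf)$ has a coboundary in $H^1(\cf)=T_p\M_a$. Up to sign, the corresponding first order deformation keeps each $E_i$ constant and replaces $\phi_i$ by $\phi_i+\epsilon[y_i,\phi_i]$. So it replaces $\cf$ by $(1+\epsilon\ad y)\cf$.

This deformation is tangent to $Y$ for $y$ in a subspace of codimension at most $s$. For such $y$, the subbundle $\U$ moves inside the constant bundle $V$ by an element of $\Hom(\U,V/\U)$ that depends linearly on $y$. Now $\mu_{\min}(\U)\ge-t$ and $\mu_{\max}(V/\U)=O(t)$. By \ref{elem}(i) and (ii), $\Hom(\U,V/\U)$ has dimension $O(t)$. We obtain a subspace $\Sigma\subset H^0(\hf/\cf)$ of codimension $O(t)$ whose elements are tangent to $Y$ and keep $\U$ and $\hf$ constant.

The space $\Sigma$ generates $\hf/\cf$ generically. Otherwise it would map to zero in a quotient line bundle, and \ref{elem}(iii) would force its codimension to be at least $Mt-O(g+1)$. We fix $M$ so large that this is impossible.

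Differentiate $\langle\U,\cf\rangle=0$ along $y\in\Sigma$. We get $\langle\U,[y,\cf]\rangle=0$, which gives the first inclusion. Thus $\langle\U,[\hf,\cf]\rangle=0$ holds at every point of $Y$. Differentiating this identity in the same way gives the second inclusion.

\ssec{Step 3: the subalgebra}
For $I\subset\{1,\dots,e\}$, let $\U_I=\U\cap\bigoplus_{i\in I}\ad E_i$. The quotient $\U/\U_I$ embeds in $V$. Hence $\deg\U_I\ge-O(t)$.

By \eqref{brackets}, the bundle $\U_{\{i\}}$ is $\cf$-stable, and it is orthogonal to $\cf$. If it is nonzero, Lemma \ref{stable} gives $n=O(t)$ and we are done. So assume that every $\U_{\{i\}}$ vanishes. Then $\hf$ generically surjects onto each $\ad E_i$.

Pass to the geometric generic fiber, and let $\hf'$ be the subalgebra generated by $[\hf,\cf]$. By \eqref{brackets}, it lies in $\hf$ and normalizes $\hf$. It surjects onto each factor, because $\gf$ is generated by its root spaces. By Goursat's lemma, $\hf'$ is a product of twisted diagonals, one for each block of a partition of $\{1,\dots,e\}$.

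Let $\iota_{ij}$ be the isomorphisms between the factors in a block. Since $\hf'$ is $\cf$-stable, $\iota_{ij}$ carries $\phi_i$ to $\phi_j$, and so $\cf\subset\hf'$. The $\hf'$-module $\hf/\hf'$ is a sum of adjoint modules of simple factors of $\hf'$, and $\cf$ acts nontrivially on each of these. But $[\cf,\hf]\subset\hf'$. Therefore $\hf=\hf'$.

Since $\hf\ne V$, some block contains two indices $i\neq j$. Then $\U_{\{i,j\}}$ is generically the graph of $-\iota_{ij}$; in particular $\iota_{ij}$ is defined over $\kb(X)$. The projection $\U_{\{i,j\}}\to\ad E_i$ is injective, with cokernel of length $-\deg\U_{\{i,j\}}=O(t)$. The map $\iota_{ij}$ is regular on its image, so its polar divisor has degree $O(t)$. Hence $\hgt(\sigma_i\sigma_j^{-1})=O(t)=O(s+b)$. \qed

\section{Betti numbers}

\ssec{}\label{harder}
By Harder \cite{H1}, every $G$-bundle over $k$ has a Borel reduction whose degree $\kappa\in X_*(T_0)$ satisfies $\langle\alpha,\kappa\rangle\ge-O(g+1)$ for all simple roots $\alpha$. The bundle $\ad E$ is filtered by line bundles of degrees $0$ and $\langle\alpha,\kappa\rangle$, $\alpha\in\Phi$. The nilradical is a subbundle of degree $\langle2\rho,\kappa\rangle$. Therefore
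$$\mu(E)\le\langle2\rho,\kappa\rangle+O(g+1),\qquad\|\kappa\|=O(\mu(E)+g+1).$$
In particular, the slopes of $R_E$ and the number $h^0(\End R_E)$ are $O(\mu(E)+g+1)$.

We call the sum of the compactly supported Betti numbers of a variety its \emph{total Betti number}.

\begin{lem}\label{katz}
Let $V$ be a vector bundle of rank $O(1)$, and suppose that $\mu_{\max}(V)$ and $g+1$ are at most $m$. Consider a subvariety of $H^0(V)\times{\bf A}^{O(m)}$ defined by equations of degree $O(1)$ of the following kinds:
\begin{itemize}
\item $O(1)$ equations on the generic fiber of $V$, with coefficients in $\kb(X)$;
\item $O(m)$ scalar equations.
\end{itemize}
Its total Betti number is at most $C^m$.
\end{lem}

\begin{proof}
By \ref{elem}(ii), $V$ embeds in a sum of $\on{rk}V$ line bundles of degree $O(m)$. So $h^0(V^{\otimes i})=O(m)$ for bounded $i$. An equation of the first kind is a linear condition on the tensor powers of the section, and it therefore amounts to $O(m)$ scalar equations. By Katz \cite[Theorem 12]{Ka}, an affine variety given by $N'$ equations of degree at most $\delta$ in $N$ variables has total Betti number at most $3(\delta+2)^{N+N'}$.
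\end{proof}

\begin{cor}\label{betti}
Let $x=(x_1,\dots,x_e)\in\Bun_S^e(\kb)$, and suppose that $b$ and the $\mu(x_i)$ are at most $n$. The fiber of $\pi_{\underline\sigma}$ over $x$ has total Betti number at most $C^n$.
\end{cor}

\begin{proof}
We may assume $\sigma_1=1$. The norm map is surjective on $\kb$-points, because $\Pc_a(\kb)$ is divisible. Since $W\lambda$ generates $X_*(T_0)$, its restriction to $\on{Pic}^0(\tX_a)\otimes\lambda$ is surjective too. Every class in $\on{Pic}^0(\tX_a)$ is a difference of two general effective divisors of degree $O(n)$.

Thus $\sigma_i$ arises from the trivial torsor in two operations. First we make modifications $\nu(\varpi_v)$, with $\|\nu\|=O(1)$, at $O(n)$ distinct unbranched points $v\notin S$, with a chosen point $w$ above each. Then we change the trivialization over $S$ by an element $\jmath_i\in J_S$.

Let $E_i$ underlie $x_i$. A point of the fiber consists of $\phi\in H^0(\ad E_1\otimes L)$ and of maps $\Gamma_i:R_{E_1}\dashrightarrow R_{E_i}$, $i\geq2$, with poles of order $O(1)$ at the points $v$. The conditions are:
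\begin{itemize}
\item $\chi(\phi)=a$, and each $\Gamma_i$ generically comes from an isomorphism of $G$-bundles;
\item $\phi|_S=\psi$ and $\Gamma_i|_S=\jmath_i$;
\item $\Gamma_i\cdot\nu_{\phi,w}(\varpi_v)$ is regular at each $v$, where $\nu_{\phi,w}$ is $\nu$ viewed as a cocharacter of the centralizer of $\phi$.
\end{itemize}
The weight projectors of $\nu_{\phi,w}$ on $R$ are regular functions on the fixed affine variety of pairs consisting of a regular semisimple element and a conjugate of it in $\on{Lie}T_0$. Once $a$ and $w$ are fixed, they are polynomials in $\phi$ of bounded degree with coefficients in $\Oc_v$. The last condition therefore gives $O(1)$ scalar equations of degree $O(1)$ at each $v$. Apply Lemma \ref{katz}.
\end{proof}

\part{Proofs of the estimates}

\section{Preparations}

\ssec{Volumes}\label{volume}
Harder's Tamagawa number formula \cite{H2} gives the cardinality of the groupoid $\Bun_S(k_j)$:
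$$\vol_j=|G(\Oc_S\otimes k_j)|\;Q^{(g-1)\dim G}\prod_i\zeta_{X_{k_j}}(d_i).$$
Write $\vol_j=A_j/B_j$, where $B_j=\prod_i(1-Q^{-d_i})(1-Q^{1-d_i})$. Both $A_j$ and $B_j$ are signed sums of $j$-th powers of at most $C^b$ Weil numbers, whose weights have absolute value $O(b)$. Also $A_1\ge q^{-O(b)}$.

\begin{lem}\label{points}
Let $\nu$ be a probability measure on $\Bun_S(k)^e$, and let $A\ge1$, $H\geq0$. Suppose that
$$\Big|\nu(x)-\prod_im_S(x_i)\Big|\le Aq^{C(b+\beta)-cH}$$
whenever $\beta\le cH$ and all $\mu(x_i)\le\beta$. Then the total variation distance between $\nu$ and $m_S^{\otimes e}$ is at most $Aq^{C'b-c'H}$.
\end{lem}

\begin{proof}
The groupoid of Borel bundles of degree $\kappa$ has cardinality at most $q^{O(g+1)-\langle2\rho,\kappa\rangle}$, by Riemann--Roch. Summing over $\kappa$ as in \ref{harder} gives $m_S(\mu>\beta)\le q^{O(b)-\beta/2}$.

Each point with $\mu\le\beta$ has measure at least $q^{-O(b+\beta)}$. So there are at most $q^{O(b+\beta)}$ such points. Take $\beta$ to be a small multiple of $H$ and sum the hypothesis over these points. Since both measures have mass $1$, this also bounds the $\nu$-measure of the remaining points.
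\end{proof}

\ssec{Hecke operators}\label{hecke}
Let ${\mathsf T}_v$ be the average over $G(\Oc_v)\lambda(\varpi_v)G(\Oc_v)$. On $G(\Oc_v)$-invariant functions in $L^2(\Omega)$ of mean zero,
\begin{equation}\label{gap}
\|{\mathsf T}_v\|\le3q^{-\deg v}.
\end{equation}
Indeed, by strong approximation \cite{Pr}, the only $G(K_v)$-invariant functions are the constants. For $r\ge2$, Oh \cite[Theorem 1.1]{Oh} bounds the spherical matrix coefficients of a unitary representation without invariant vectors by the Harish-Chandra function of $PGL(2)$, evaluated on the highest root. For $SL(2)$ the same bound follows from Drinfeld's proof of the Ramanujan conjecture \cite{Dr}.

\begin{lem}\label{lisse}
Let $f:{\mathcal N}\to Y$ be a smooth proper Deligne--Mumford stack of relative dimension $d$ over a smooth variety. Let $\mathcal F$ be an $\ell$-adic complex in degrees $\le\delta$. Suppose that $\mathcal F$ is universally locally acyclic outside a closed substack whose fibers have dimension at most $d-s$. Then $R^if_*{\mathcal F}$ is lisse for $i\ge2d-s+\delta+2$.
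\end{lem}

\begin{proof}
Pull back to a strictly henselian trait. The sheaf of vanishing cycles in degree $\delta+j$ has support of dimension at most $d-s$ by hypothesis. The dimension is also at most $d-j$, by the semiperversity of nearby cycles. The cohomology of this sheaf contributes only in total degrees at most $\delta+j+(d-s)+(d-j)$. Hence all specialization maps are isomorphisms in the stated range.
\end{proof}

\begin{lem}\label{weights}
Let $Y$ be a smooth geometrically connected variety over $k$. Let $t_j$ be the trace function on $Y(k_j)$ of a signed sum of mixed lisse sheaves of total rank $N$. If $\sum_y|t_j(y)|^2\ll Q^{\dim Y+w}$, then $|t_1(y)|\le Nq^{w/2}$ for all $y\in Y(k)$.
\end{lem}

\begin{proof}
Write the virtual sheaf as $\sum n_\alpha{\mathcal L}_\alpha$, with distinct irreducible ${\mathcal L}_\alpha$ and $n_\alpha\ne0$. These sheaves are pure \cite{De}. Let $w'$ be the largest weight, and let $\mathcal L$ be the part of weight $w'$.

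By the trace formula and \cite{De}, $Q^{-\dim Y-w'}\sum_y|t_j(y)|^2$ differs by $o(1)$ from the trace of $\on{Frob}^j$ on the geometric coinvariants of ${\mathcal L}\otimes{\mathcal L}^\vee$. All eigenvalues there have absolute value $1$. By Schur's lemma, the eigenvalue $1$ has virtual multiplicity $\sum n_\alpha^2>0$, the sum being over the constituents of $\mathcal L$. The Ces\`aro mean over $j$ is therefore positive, and so $w'\le w$.
\end{proof}

\section{Proof of Theorem \ref{crude}}\label{seccrude}

\ssec{}
Let $Y$ be the $e$-fold fiber product of $\Pc^S$ over $\A^S$. It is smooth, and its points are pairs $y=(a,\underline\sigma)$. Fix $x\in\Bun_S(k)^e$. For $y\in Y(k_j)$ put
$$D_j(y)=\sum_{p\in\M_a^S(k_j)}\Big(\prod_i{\bf 1}_{x_i}(\sigma_ip)-\prod_im_S(x_i)\Big),$$
where the indicator functions and the measure are taken over $k_j$. Consider the mean square estimate
\begin{equation}\label{mean}
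\sum_{y\in Y(k_j)}|D_j(y)|^2\ll Q^{\dim Y+2d+Cb-cn}.
\end{equation}

Step 1 proves \eqref{mean} for $e=1$. Steps 2 and 3 show that \eqref{mean} implies the theorem for the same $e$. Step 4 deduces \eqref{mean} for all $e$ from the theorem for $e=1$.

\ssec{Step 1: the mean square for one factor}
Here $D_j$ does not depend on $\sigma_1$, so we may replace $Y$ by $\A^S$. Work over $k_j$. Put $F={\bf 1}_x-m_S(x)$ and $m=\lfloor\varepsilon n\rfloor$, where $\varepsilon$ is a small constant.

Let ${\mathcal W}_a$ be the set of points of $\tX_a$ above completely split places $v\notin S$ of degree $m$. By Weil's bound, $|{\mathcal W}_a|\sim Q^m/m$, uniformly in $a$. Each $\lambda_w$ permutes $\M^S_a(k_j)$, so
$$|{\mathcal W}_a|\,D_j(a)=\sum_pf(p),\qquad f(p)=\sum_{w\in{\mathcal W}_a}F(\lambda_wp).$$

Call $p$, or its image in $\Bun_S$, \emph{good} if $\mu(E)\le n/2$. By Lemma \ref{slope}, the other points form a locus of codimension at least $cn-b$ in each fiber. They contribute $\ll Q^{d+Cb-cn}$ to $D_j(a)$, which is acceptable.

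Write $f=\sum_vf_v$, where $v$ runs over all places of degree $m$ outside $S$. The function $f_v$ makes sense for an arbitrary Higgs field $\phi$ on a point $x'\in\Bun_S(k_j)$. It vanishes unless $\phi(v)$ is regular semisimple with split centralizer. In that case it is the sum of $F$ over the $|W|$ modifications of type $\lambda$ along the centralizer. It depends only on $x'$ and on $\phi$ modulo $\varpi_v^{n_0}$, where $n_0=O(1)$.

Let $x'$ be good. For small $\varepsilon$ we have $H^1(\ad E\otimes L(-S-n_0v-n_0v'))=0$. So the fields with $\phi|_S=\psi$ form an affine space of dimension
$$N=(n+1-g-\deg S)\dim G\le\dim\A^S+d+O(b),$$
and their jets at distinct places $v,v'$ are independent and uniformly distributed. The group $G(\Oc_v)$ acts transitively on the modifications of type $\lambda$. Hence
$$\Av_\phi f_v=\gamma_v\,{\mathsf T}_vF(x'),\qquad\Av_\phi|f_v|^2\le|W|^2,$$
where $0\le\gamma_v\le|W|$ is independent of $x'$. By \eqref{gap},
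$$\int_{x'\ \rm good}\Av_\phi|f|^2\le|W|^2\Big(\sum_v1+\sum_{v\ne v'}\|{\mathsf T}_vF\|\,\|{\mathsf T}_{v'}F\|\Big)\ll Q^m.$$

It follows that $\sum_a\sum_{p\ \rm good}|f(p)|^2\ll\vol_j\,Q^{N+m}$. Each fiber $\M^S_a(k_j)$ has $\ll Q^{d+Cb}$ points. By Cauchy--Schwarz, the good points contribute $\ll Q^{N+d+Cb-m}$ to $\sum_a|D_j(a)|^2$. This proves \eqref{mean} for $e=1$.

\ssec{Step 2: from the mean square to a given point}
Assume \eqref{mean}. We prove the theorem for $\eta=1$ at a point $y_0=(a,\underline\sigma)\in Y(k)$. Put $H=H(\underline\sigma)$. Suppose $\mu(x_i)\le\beta\le cH$, and put $b'=b+\beta$.

The maps $\pi_{\underline\sigma}$ descend to a map
$$\pi:\M\times_\A Y\to{\mathcal B}:=[\Bun_S^e/J_S].$$
The projection $f:\M\times_\A Y\to Y$ is smooth and proper. By Theorem \ref{trans} and properness, there is an open neighborhood of $y_0$ over which $(f,\pi)$ is smooth outside a closed substack of fiberwise codimension at least $s=cH-b$. We replace $Y$ by a connected smooth affine chart of this neighborhood to which $y_0$ lifts \cite[6.3]{LMB}. This chart is geometrically connected, and \eqref{mean} remains valid on it.

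Let $N_j(y)$ be the number of $k_j$-points of the fiber of $\pi_{\underline\sigma}$ over $x$. Consider
\begin{equation}\label{virtual}
A_j^eN_j(y)-B_j^e\,|\M_a^S(k_j)|=A_j^e\prod_i|\Aut(x_i)(k_j)|\cdot D_j(y).
\end{equation}
Both terms on the left are trace functions on $Y$.

The function $|\M^S_a(k_j)|$ comes from lisse sheaves of total rank at most $C^n$. Indeed, $\M^S\to\M$ is a torsor under the fixed group $J_S$, whose total Betti number is at most $C^b$, and $f$ is smooth and proper with total Betti number $4^d$ in each fiber.

The function $N_j$ comes from $Rf_*\pi^*x_!\Ql$, where $x$ is viewed as a map $\on{Spec}k\to{\mathcal B}$. By base change, the stalks of this complex are the compactly supported cohomology groups of the fibers of $\pi_{\underline\sigma}$ over $x$. They have total dimension at most $C^n$, by Corollary \ref{betti}. The complex $x_!\Ql$ lies in degrees at most $2\dim\Aut_{\mathcal B}(x)=O(b')$. Its pull-back is universally locally acyclic over $Y$ wherever $(f,\pi)$ is smooth. By Lemma \ref{lisse}, the cohomology sheaves of degree at least $2d-s+O(b')$ are lisse. By Deligne's bound on weights, the others contribute at most $C^nQ^{d-s/2+O(b')}$ to \eqref{virtual}.

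Up to this error, \eqref{virtual} is thus the trace function of a signed sum of mixed lisse sheaves of total rank at most $C^n$. By \eqref{mean}, the sum of the squared absolute values of this trace function is $\ll Q^{\dim Y+2d+Cb'-cH}$. Lemma \ref{weights} now gives
$$|D_1(y_0)|\le C^nq^{d+Cb'-cH}.$$
On the other hand, $|\M_a^S(k)|=|\Pc^S_a(k)|\ge(\sqrt q-1)^{2d}\ge C^{-n}q^d$. Divide, and apply Lemma \ref{points}.

\ssec{Step 3: characters}
By multilinearity we may assume that $F_1$ has mean zero, the case of constant functions being clear. We may also assume $q^{cH}\ge C^n$, since otherwise the claim is trivial. Put $m=\lfloor\varepsilon H\rfloor$ for a small constant $\varepsilon$. The curve $\tX_a$ has genus $O(n)$, so Weil's bound provides at least $q^{m/2}$ completely split places $v\notin S$ of degree $m$. Choose a point $w$ above each.

Put $\Psi(p)=\prod_iF_i(\sigma_ip)$. Translation invariance and Cauchy--Schwarz give
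$$\big|\Av_p\eta(p)\Psi(p)\big|^2\le Cq^{-m/2}+\max_{v\ne v'}\big|\Av_p\Psi(\lambda_wp)\overline{\Psi(\lambda_{w'}p)}\big|.$$

Pass to the level $S'=S+n_0(v+v')$, extending $\psi$ by the elements of $\on{Lie}T_0$ that $w$ and $w'$ determine. The centralizer is a torus at $v$ and $v'$. By Lang's theorem, the $\sigma_i$ lift to $\Pc_a^{S'}(k)$, and the uniform measure on $\M^{S'}_a(k)$ projects to the uniform measure on $\M_a^S(k)$.

The last average is then an untwisted average for the functions
$$y\mapsto F_i(y\lambda(\varpi_v))\,\overline{F_i(y\lambda(\varpi_{v'}))}$$
of level $S'$. Their means are $\langle{\mathsf T}_vF_i,{\mathsf T}_{v'}F_i\rangle$, and the first of these is $O(q^{-2m})$. By Step 2, the average is at most $Cq^{-2m}+C^nq^{C(b+m)-cH}$. This suffices if $\varepsilon$ is small.

\ssec{Step 4: the mean square for several factors}
Fix $a\in\A^S(k_j)$. If $\M^S_a(k_j)$ is empty, then $D_j$ vanishes above $a$. Otherwise, let $\widehat f_i(\eta)$ be the normalized Fourier coefficients of ${\bf 1}_{x_i}$ on $\M_a^S(k_j)$. By Parseval's identity,
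$$\Av_{\underline\sigma}\Big|\Av_p\prod_i{\bf 1}_{x_i}(\sigma_ip)-\prod_i\widehat f_i(1)\Big|^2=\sum_{\substack{\eta_1\cdots\eta_e=1\\ \text{not all trivial}}}\prod_i|\widehat f_i(\eta_i)|^2\le e\max_{i,\ \eta\ne1}|\widehat f_i(\eta)|^2.$$
The theorem for $e=1$ over $k_j$ gives $\widehat f_i(\eta)-\delta_{\eta,1}m_S(x_i)\ll Q^{Cb-cn}$, uniformly in $a$ and $\eta$. Summing over $a$ yields \eqref{mean}. \qed

\section{Proof of Theorem \ref{main}}\label{secmain}

\ssec{}
We first pass from a Hitchin fiber to a packet. The element $\xi$ trivializes $E$ over $S$, and so determines $\psi$. At level $S$, the packet is an orbit of the image of $T(\Ade)$ in $\Pc^S_a(k)$. This image contains all norms from $\tX_a$, and hence all $|W|$-th powers. Its index is therefore at most $|W|^{2d}C^b\leq C^n$.

Sum Theorem \ref{crude} over the characters of the quotient, and use Lemma \ref{heights}. For every $q$ we obtain
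\begin{equation}\label{packet}
\Delta\le C^nq^{Cb-cH}.
\end{equation}
For $e=1$ we have $H=n$, and the theorem follows once $q_0$ is large.

\ssec{Short translates}\label{theta}
Let $t\in T(\Ade)$. Choose $\tau\in T_{ad}(K)$ such that $u=\xi^{-1}\tau^{-1}t\xi$ has $|u|=\hgt(t)$. Conjugation by $\tau$ is a $K$-automorphism of $G$. So
$$\Theta(y)=(\tau y\xi^{-1}\tau^{-1})\,t\xi$$
is a measure-preserving bijection of $\Omega$. It satisfies
$$\Theta(z\xi)=zt\xi\quad(z\in T(\Ade)),\qquad\Theta(yh)=\Theta(y)\,u^{-1}hu\quad(h\in G(\Ade)).$$

Put $D=\sum_v|u|_v\,v$. The Cartan decomposition of $u$ and the Iwahori factorization show that $u^{-1}U_{S+D}\,u\subset U_S$. Thus, if $F$ has level $S$, then $F\circ\Theta$ has level $S+D$, where $\deg D=\hgt(t)$.

\begin{prop}\label{scale}
Let $e\ge2$ and $q\geq q_0$, and put $H^+=\min\big(n,\max_{i,j}\hgt(t_it_j^{-1})\big)$. Then $\Delta\le C^{H^+}q^{Cb-cH}$.
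\end{prop}

\begin{proof}
By \eqref{packet} we may assume that $H^+\le\varepsilon n$ for a small constant $\varepsilon$. Replacing $\xi$ by $t_1\xi$, we may assume $t_1=1$. Let $\tau_i$, $u_i$, $\Theta_i$ be attached to $t_i$, with $\Theta_1$ the identity. The function $\prod_iF_i\circ\Theta_i$ has a level $S'\geq S$ of degree $O(H^+)$. By the case of one factor,
\begin{equation}\label{heckeint}
\int_{[T]}\prod_iF_i(zt_i\xi)\,dz=\int_\Omega\prod_iF_i\circ\Theta_i+O(q^{-cn}).
\end{equation}

By Lemma \ref{points}, it suffices to estimate the right hand integral for $F_i={\bf 1}_{x_i}$, where $\mu(x_i)\le\beta\le cH$. Let $I_j$ be this integral for the same data over $k_j$. By Lemma \ref{heights}, the heights do not change under extension of constants. So \eqref{packet} and \eqref{heckeint}, applied over $k_j$, give
\begin{equation}\label{asym}
I_j-\prod_im_S(x_i)\ll Q^{Cb-cH}.
\end{equation}
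The implied constant is exponential in $n$. We now replace it by $C^{H^+}$, by counting $I_j$ with a small variety.

Choose representatives $x_i\in G(\Ade)$. Let $\mathcal H$ be the connected algebraic group with ${\mathcal H}(k)=U_S/U_{S'}$. Let $\mathcal Z$ be the variety of points $h\in{\mathcal H}$ together with isomorphisms $\Theta_i(x_1h)\simeq x_i$ in $\Bun_S$, for $i\ge2$. Then
$$I_j=\frac{|{\mathcal Z}(k_j)|}{\vol_j\cdot|{\mathcal H}(k_j)|\cdot\prod_i|\Aut(x_i)(k_j)|}.$$

To write equations for $\mathcal Z$, lift $\tau_i$ to a linear map $\widetilde\tau_i$ over $K$ on each summand of $R$. Then $R(\Theta_i(y))=\widetilde\tau_iR(y)\widetilde u_i$, where $\widetilde u_i$ lifts $u_i$. An isomorphism as above is an element $\Gamma_i\in R(G(K))\widetilde\tau_i$ such that
$$R(x_i)^{-1}\,\Gamma_i\,R(x_1)R(h)\,\widetilde u_i\in R(U_S).$$
On each summand, $\widetilde u_i$ is a scalar idele times a matrix which, together with its inverse, has poles of order $O(|u_i|_v)$ at each $v$. Its determinant is a principal idele, so the scalar has degree $O(H^+)$.

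By \ref{harder}, $\Gamma_i$ is therefore a section of a bundle with $\mu_{\max}=O(H^+)$. It satisfies $O(1)$ equations of bounded degree over $K$, and $O(H^+)$ scalar equations of bounded degree at the points of $S'$. Here we enlarge $S'$ by a bounded factor, so that these equations involve $h$ only modulo $U_{S'}$. By Lemma \ref{katz}, the total Betti number of $\mathcal Z$ is at most $C^{H^+}$.

It follows that
$$s_j=A_j^{e-1}B_j\,|{\mathcal Z}(k_j)|-B_j^e\,|{\mathcal H}(k_j)|$$
is a signed sum of $j$-th powers of at most $C^{H^+}$ Weil numbers. It equals the left side of \eqref{asym} multiplied by $A_j^e|{\mathcal H}(k_j)|\prod_i|\Aut(x_i)(k_j)|$. So $s_j\ll Q^{\dim{\mathcal H}+C(b+\beta)-cH}$. Lemma \ref{weights}, applied to a point, gives
$$|s_1|\le C^{H^+}q^{\dim{\mathcal H}+C(b+\beta)-cH}.$$
Since $|{\mathcal H}(k)|\ge C^{-H^+}q^{\dim{\mathcal H}}$, this is the hypothesis of Lemma \ref{points} with $A=C^{H^+}$.
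\end{proof}

\ssec{End of the proof}\label{end}
We use induction on $e$. Let $e\ge2$, and let $M>2$ be a large constant. Among the numbers $t=H^+/M^j$ with $1\le j\le e^2$, there is one for which no height $\hgt(t_it_{i'}^{-1})$ lies in the interval $(t,Mt)$. By subadditivity, the condition $\hgt(t_it_{i'}^{-1})\le t$ is an equivalence relation on the indices. There are at least two classes, since $t<H^+$.

Choose a representative $i(I)$ in each class $I$. By \ref{theta}, there is a function $F_I$, bounded by $1$, such that
$$\prod_{i\in I}F_i(zt_i\xi)=F_I(zt_{i(I)}\xi)\qquad(z\in T(\Ade)).$$
The functions $F_I$ have a common level of degree at most $\deg S+et$. The mutual heights of the representatives are at least $Mt$. Proposition \ref{scale} gives
$$\Big|\int_{[T]}\prod_iF_i(zt_i\xi)\,dz-\prod_I\int_\Omega F_I\Big|\le C^{H^+}q^{C(b+et)-cMt}.$$
The case of one factor gives, for each $I$,
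$$\Big|\int_\Omega F_I-\int_{[T]}\prod_{i\in I}F_i(zt_i\xi)\,dz\Big|\le q^{C(b+et)-cn}.$$

The constants here do not depend on $M$, so we may take $M\geq2Ce/c$. We have $Mt\le n$ and $t\ge M^{-e^2}H^+$. After increasing $q_0$, both errors are at most $q^{Cb-c'H^+}\le q^{Cb-c'H}$.

Each class has fewer than $e$ elements. By induction, the last integral differs from $\prod_{i\in I}\int F_i$ by at most $q^{Cb-cH}$. This proves Theorem \ref{main}. \qed

\end{document}
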